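\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathsf E}
\newcommand{\Sm}{|\mathbb S^{m}|}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\diam}{diam}
\begin{document}
\title[The area of a convex boundary]{On the area of a convex boundary under nonnegative Ricci curvature in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
X. Wang conjectured that if a compact $n$-manifold has nonnegative Ricci curvature and boundary principal curvatures at least $1$, then its boundary has area at most $|\mathbb S^{n-1}|$. We prove this for all sufficiently large $n$, with equality only for the Euclidean unit ball. In every dimension we prove it when the ratio of volume to area is close to that of the ball.
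\end{abstract}
\maketitle

\section{Introduction}

Let $(M^n,g)$, $n\ge3$, be a compact connected Riemannian manifold with volume $V$ and smooth nonempty boundary $\Sigma$, whose second fundamental form is $\Pi$. We assume throughout that
\begin{equation}\label{hyp}
Ric\ge0,\qquad \Pi\ge1 .
\end{equation}
A boundary analogue of Bishop's theorem would say that the unit ball is the largest such manifold. Wang \cite[Conjecture 2]{W} formulated this as follows.

\begin{conjecture}
Under \eqref{hyp}, $|\Sigma|\le|\mathbb S^{n-1}|$.
\end{conjecture}

He proved it for $n=3$, using Hersch's inequality, and under nonnegative sectional curvature, using the Gauss equation. Ge \cite{G} treated Alexandrov spaces. For $n\ge4$ the difficulty is that \eqref{hyp} gives no bound on the curvature of $\Sigma$. Wang proposed to derive the conjecture from a Liouville theorem for a nonlinear Neumann problem, but that statement has turned out to be false \cite{JS}, as has Escobar's related conjecture on the Steklov eigenvalue \cite{SWW,GH}. The area conjecture is recorded as open by Yan and Zhu \cite{YZ}, who showed that a complete manifold satisfying \eqref{hyp} is compact. Our main result is the following.

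\begin{theorem}\label{main}
There is $n_0$ such that, for $n\ge n_0$, \eqref{hyp} implies
\[
|\Sigma|\le|\mathbb S^{n-1}|,\qquad V\le|\mathbb B^n|.
\]
Equality in either inequality holds only for the Euclidean unit ball.
\end{theorem}

One always has $nV\le|\Sigma|$. Part of the proof works in every dimension.

\begin{theorem}\label{local}
There is an absolute constant $C_0$ with the following property. If $n\ge3$, \eqref{hyp} holds and $nV\ge(1-n^{-C_0n^2})|\Sigma|$, then $|\Sigma|\le|\mathbb S^{n-1}|$, with equality only for the unit ball.
\end{theorem}

We have not computed $n_0$. For $4\le n<n_0$ this paper gives only Theorem \ref{local}, not the full conjecture.

The idea is to label each point of $M$ by the place where its gradient line for the torsion function meets $\Sigma$, and to measure how fast a diffusion forgets the label. For the ball, after a time change and passage to a cone, this is exactly the problem of an Ornstein--Uhlenbeck process in $\mathbb R^n$ forgetting its starting point. In general there are errors, and in high dimensions they are smaller than the extra curvature that accompanies them. This forces a manifold with $|\Sigma|\ge|\mathbb S^{n-1}|$ to satisfy the hypothesis of Theorem \ref{local}.

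Several tools come from elsewhere. We use the $P$-function of Weinberger \cite{We}, the $\Gamma_2$ calculus \cite{BGL,FW}, its behavior on cones \cite{Ke} and under time change (see \cite{BT} and the work of Sturm cited there), and the derivatives of mutual information along a heat flow (see \cite{WJ}). The Fisher metric of a heat kernel has recently been used in geometry by Chow and Koirala \cite{CK,Ko}. The proof of Theorem \ref{local} is in the spirit of Cheeger and Colding \cite{CC}.

Section 2 collects estimates for distance functions and the torsion function. Theorem \ref{local} is proved in Section 3. Section 4 introduces the time change and studies its heat flow, and Section 5 proves Theorem \ref{main}.

\section{Distance functions and the torsion function}

Put $m=n-1$. Let $\nu$ be the outer normal, $H=\tr\Pi$, $\rho$ the inradius, and $f_\Sigma$ the mean of $f$ on $\Sigma$. The letters $C,c$ denote positive absolute constants. It is standard that $\Sigma$ is connected, $\rho\le1$ and $\Delta d(\cdot,\Sigma)\le0$. The interior of a minimizing geodesic avoids $\Sigma$, so the Bishop--Gromov inequality and the segment inequality \cite{CC} hold in $M$. We recall the inequalities of Reilly \cite{R}, Xia \cite{X} and Escobar \cite{E} under \eqref{hyp}:
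\begin{gather}
\int_M(\Delta f)^2-|\nabla^2f|^2\ge\int_\Sigma 2f_\nu\Delta_\Sigma f+mf_\nu^2+|\nabla_\Sigma f|^2,\label{reilly}\\
m\int_\Sigma(f-f_\Sigma)^2\le\int_\Sigma|\nabla_\Sigma f|^2,\qquad
\int_\Sigma(f-f_\Sigma)^2\le2\int_M|\nabla f|^2.\label{xe}
\end{gather}

For an interior point $y$ let $r=d(y,\cdot)$ and $\chi=\partial_\nu r$. The measure $\omega=m/r-\Delta r$ is nonnegative, and the divergence theorem gives
\begin{equation}\label{flux}
\mathfrak D:=\Sm-\int_\Sigma\chi r^{-m}=\int_Mr^{-m}d\omega\ge0 .
\end{equation}

\begin{lemma}\label{dist}
If $\psi$ is smooth and nonnegative on $r(\Sigma)$, then
\[
\int_\Sigma\psi(r)\Big(\frac1{\chi^2}+m-1-\frac m{r\chi}\Big)-\psi'(r)\Big(\frac1\chi-\chi\Big)\le0 .
\]
\end{lemma}

\begin{proof}
By strict convexity $\chi=(1-|\nabla_\Sigma r|^2)^{1/2}$ has a positive lower bound, and $r$ is smooth near almost every point of $\Sigma$. At such a point $\nabla^2r(\nabla r,\cdot)=0$ gives
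\[
\frac mr\ge\Delta r=\chi\dv_\Sigma\frac{\nabla_\Sigma r}\chi+H\chi+\frac{\Pi(\nabla_\Sigma r,\nabla_\Sigma r)}\chi
\ge\chi\dv_\Sigma\frac{\nabla_\Sigma r}\chi+(m-1)\chi+\frac1\chi .
\]
Since $r|_\Sigma$ is semiconcave and $\xi\mapsto-(1-|\xi|^2)^{1/2}$ is convex, the singular part of this divergence is nonpositive. Multiply by $\psi/\chi$ and integrate.
\end{proof}

\begin{lemma}\label{crude}
The first nonzero Neumann eigenvalue of $M$ is at least $1/(4\rho)$, and $\diam M\le Cn\sqrt\rho$. If $n$ is large and $|\Sigma|\ge\Sm$, then $|\Sigma|\le Cm^8V$.
\end{lemma}

\begin{proof}
Let $w$ be the norm of the gradient of a Neumann eigenfunction with eigenvalue $\lambda$. By \eqref{reilly}, $\lambda\int w^2\ge\int|\nabla w|^2+\int_\Sigma w^2$. With $d=d(\cdot,\Sigma)$ we have $\dv((d-\rho)\nabla d)\ge1$, so $\int w^2\le2\rho\int_\Sigma w^2+4\rho^2\int|\nabla w|^2$. Hence $\lambda\ge1/(4\rho)$. Cheng's bound $\lambda_1\le Cn^2/(\diam M)^2$ \cite{Ch}, whose proof applies because $\chi\ge0$, gives the diameter estimate.

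Take $y$ at distance $\rho$ from $\Sigma$. Lemma \ref{dist} with $\psi=1$ gives $\int\chi^{-2}\le(m/\rho)^2|\Sigma|$, so $|\Sigma|\le(m/\rho)\int\chi$ by H\"older's inequality. By \eqref{flux}, $\int\chi\le(Cn\sqrt\rho)^m\Sm$, which forces $\rho\ge cm^{-3}$. Finally $\rho\int\chi\le\int r\chi\le nV$.
\end{proof}

Let $\Delta u=n$ in $M$ and $u=1/2$ on $\Sigma$, and put
\[
X=\nabla u,\qquad A=\nabla^2u-g,\qquad P=|\nabla u|^2-2u,\qquad \delta=1-u_\nu .
\]
Then $u_\nu>0$, $\int_\Sigma u_\nu=nV$, and
\begin{equation}\label{P}
\Delta P\ge2|A|^2,\qquad \partial_\nu P=2u_\nu(m-Hu_\nu)\le2mu_\nu\delta .
\end{equation}
The maximum principle gives $P\le0$. Thus $\delta\ge0$, $u\ge0$ and $nV\le|\Sigma|$. If $u$ vanishes somewhere, then $P\equiv0$ and $\nabla^2u=g$, so $M$ is the unit ball.

\section{Manifolds close to the ball}

In this section we prove Theorem \ref{local}. Here $a\lesssim b$ means $a\le n^{Cn}b$, and $\av$ denotes an average. For harmonic functions on interior balls,
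\begin{equation}\label{int}
\sup_{B_s}(|h|+s|\nabla h|)\lesssim\av_{B_{2s}}|h|,\qquad
\sup_{B_s}|\nabla h|^2\lesssim\av_{B_{8s}}|\nabla h|^2 .
\end{equation}
The first estimate follows from the Cheng--Yau estimate \cite{CY}, whose constant is polynomial in $n$, and volume comparison, applied where $d(\cdot,\partial B_{2s})^n|h|$ is largest. The second then follows from the Poincar\'e inequality given by the segment inequality.

Let $\eta=n^{-C_0n^2}$ and suppose $|\Sigma|\ge\Sm$. We must show that $M$ is the unit ball. Since $V\le\rho|\Sigma|$, we have $\rho\ge1/(2n)$. By Lemma \ref{crude}, $V$ and $|\Sigma|$ are comparable to $1$, and balls of radius $s\le1$ have volume $\gtrsim s^n$. As $\Delta d(\cdot,\Sigma)\le0$, also $|\Sigma\cap B_s(x)|\gtrsim s^m$ for $x\in\Sigma$. Let $y$ be a minimum point of $u$, $r=d(y,\cdot)$ and $B_s=B_s(y)$.

\smallskip\noindent\emph{Step 1: $r$ is almost $1$ on $\Sigma$.}
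Laplacian comparison gives $1/2-u(y)\ge\rho^2/2$. Since $|\nabla u|\le1$, we get $d(y,\Sigma)\gtrsim1$. Apply the mean value inequality and \eqref{int} to the positive harmonic function $u-u(y)+n(s^2-t^2)/2$ on a ball in $M\times\mathbb R$. This gives
\begin{equation}\label{gradu}
|\nabla u|\lesssim s\quad\text{on }B_s .
\end{equation}
By \eqref{P}, $\int|A|^2\le m\eta|\Sigma|$. Let $s=\eta^{1/4n}$ and $x\in M$. The segment inequality gives a geodesic from $B_s$ to $B_s(x)$ on which $\int|A|\lesssim\eta^{1/4}$. Therefore $|2u(x)-2u(y)-r(x)^2|\lesssim s$. Bishop's inequality and $V\ge(1-\eta)|\mathbb B^n|$ now give $u(y)\lesssim s$. Hence
\[
\beta:=\sup_\Sigma|r-1|\lesssim\eta^{1/4n},
\]
and by choosing $C_0$ we can make $\beta$ smaller than any fixed power of $n^{-n}$.

\smallskip\noindent\emph{Step 2: $r-1$ is almost a first eigenfunction.}
On $\Sigma$ put $\phi=r-1$, $e=1/\chi-1$ and $a^2=\int_\Sigma(\phi^2+e+e^2)$. Let $\Xi$ be the integrand of Lemma \ref{dist} for $\psi=1-m\phi$, plus $\chi r^{-m}-1$. Then $\int\Xi\le-\mathfrak D$. As a function of $(\phi,e)$,
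\[
\Xi(0,e)=e^2+2e+\frac{(m-1)e}{1+e}\ge e^2+\frac n2(1-\chi^2),\qquad
\Xi(\phi,0)=-\frac{nm}2\phi^2+O(m^3|\phi|^3),
\]
and the mixed terms are $O(m^2|\phi|(e+e^2))$. Thus
\[
\mathfrak D+\int e^2+\frac n2\int(|\nabla_\Sigma\phi|^2-m\phi^2)\lesssim\beta a^2 .
\]
Since $e\lesssim|\nabla_\Sigma\phi|^2+e^2$, it follows that $a^2\lesssim\int\phi^2\lesssim\beta^2$. Lemma \ref{dist} with $\psi=1$ gives $\int\phi\lesssim a^2$, and $\int\chi r^{-m}\le|\Sigma|$ gives $-\int\phi\lesssim a^2$. Using \eqref{xe} we obtain, for $f=(r^2-1)/2=\phi+\phi^2/2$,
\begin{equation}\label{eig}
\mathfrak D\lesssim\beta a^2,\qquad
\int|\nabla_\Sigma f|^2-m(f-f_\Sigma)^2\lesssim\beta a^2,\qquad
a^2\lesssim\int(f-f_\Sigma)^2\lesssim a^2 .
\end{equation}
If $a=0$, then $\omega=0$ and $u=r^2/2$, so $M$ is the ball. Suppose $a>0$. Since $\phi$ is $1$-Lipschitz, $\beta^{m+2}\lesssim a^2$, whence
\begin{equation}\label{loga}
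\log(1/a)\lesssim\log(1/\beta).
\end{equation}

Write $f=f_\Sigma+f_1+f_2$, where $f_1$ is the component with eigenvalues in $[m,m+\sqrt\beta]$. Let $h,h_1,h_2$ be the harmonic extensions of $f,f_1,f_2$. By \eqref{eig}, $\int f_2^2\lesssim\sqrt\beta a^2$. Integrating $(1/2-u)\Delta h_i^2\ge0$ gives $n\int h_i^2\le\int_\Sigma f_i^2$. So on $B_{1/2}$ we have $|\nabla h_1|\lesssim a$ and $|\nabla h_2|\lesssim\beta^{1/4}a$. By \eqref{reilly},
\[
\int_M|\nabla^2h_1|^2+\int_\Sigma(\partial_\nu h_1-f_1)^2\lesssim\sqrt\beta a^2 .
\]
Thus $\int|\nabla h_1|^2\gtrsim a^2$. The Neumann Poincar\'e inequality for $|\nabla h_1|$ then gives
\begin{equation}\label{start}
\av_{B_{1/20}}|\nabla h_1|^2\gtrsim a^2 .
\end{equation}
We shall show that this persists down to a scale where it contradicts \eqref{gradu}.

\smallskip\noindent\emph{Step 3: passing to small scales.}
Put $U=u+h$ and $w=r^2/2-U$. Then $-\Delta w=r\omega$, $w|_\Sigma=0$ and $0\le w\lesssim1$. Testing with $1/2-u$ gives $\int w\lesssim\mathfrak D$. The derivative of $s^{-m}\int_{\partial B_s}w$ on $(0,3/4)$ is bounded below by minus a measure of mass $\lesssim\mathfrak D$, by \eqref{flux}. Hence $\av_{B_s}w\lesssim\mathfrak D$ for $s\le1/2$.

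Let $K$ be a large fixed power of $n^n$, chosen before $C_0$, and allow the constants in this step to contain powers of $K$. Let $a/K\le s\le1/10$. On $B_{4s}$ we have $|\nabla w|\lesssim s$, and so $w\lesssim s^2$. Caccioppoli's inequality gives
\begin{equation}\label{w}
\av_{B_{2s}}|\nabla w|^2\lesssim\mathfrak D\lesssim\beta s^2 .
\end{equation}
Consequently $P'=|\nabla U|^2-2U$ satisfies $|P'|\lesssim s^2$ on $B_{2s}$ and $\av_{B_{2s}}|P'|\lesssim\sqrt\beta s^2$. Let $A'=\nabla^2U-g$, and integrate $\Delta P'\ge2|A'|^2$ against a radial cutoff. The Laplacian of the cutoff is $O(ns^{-2})$ plus a measure of mass $\lesssim s^{n-2}\mathfrak D$. We get $\av_{B_s}|A'|^2\lesssim\sqrt\beta$.

Let $Y=\nabla U$ and $\xi=Yh_1-h_1$. Then
\[
\nabla\xi=\nabla^2h_1\,Y+A'\nabla h_1,\qquad\Delta\xi=2\dv(A'\nabla h_1),
\]
and $\av_{B_{1/10}}|\nabla\xi|^2\lesssim\sqrt\beta a^2$. Let $\xi_j$ be the harmonic replacement of $\xi$ on $B_{10^{-j}}$. The energy estimate gives $\av|\nabla(\xi-\xi_j)|^2\lesssim\sqrt\beta a^2$ on that ball. By \eqref{int}, $|\nabla(\xi_{j+1}-\xi_j)|\lesssim\beta^{1/4}a$ on $B_{10^{-j-2}}$. Summing, with $l=\log(K/a)$,
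\[
\av_{B_s}|\nabla\xi|\lesssim\beta^{1/4}l\,a,\qquad\text{so}\qquad
\av_{B_s}\big|Y|\nabla h_1|^2\big|\lesssim\beta^{1/4}l\,a^2 .
\]
Let $E(s)=s^{-n}\int\zeta(r/s)|\nabla h_1|^2$, where $\zeta$ is a cutoff equal to $1$ on $[0,1/2]$ and supported in $[0,1)$. Since $\dv Y=n$ and $Y=r\nabla r-\nabla w$, integration by parts and \eqref{w} give $|sE'(s)|\lesssim\beta^{1/4}l\,a^2$. By \eqref{loga}, the total variation of $E$ on $[a/K,1/10]$ is negligible compared with $a^2$. So \eqref{start} yields
\[
\av_{B_{a/K}}|\nabla h_1|^2\ge n^{-Cn}a^2,
\]
with $C$ independent of $K$. But $\nabla h_1=r\nabla r-\nabla w-\nabla u-\nabla h_2$, so by \eqref{gradu} and \eqref{w} the same average is at most $n^{Cn}(K^{-2}+K^C\sqrt\beta)a^2$. This is a contradiction when $K$, and then $C_0$, are large. Theorem \ref{local} is proved.

\section{A time change and its heat flow}

From now on $n$ is large and $\lesssim$ involves only absolute constants. We assume that $|\Sigma|\ge\Sm$ and that $M$ is not the ball, so that $u>0$. Put
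\begin{gather*}
\sigma=\sqrt{2u},\qquad\eps=-P/\sigma^2\in[0,1],\qquad\hat A=A+\eps I,\\
\tilde g=\sigma^{-2}g,\qquad L=\sigma^2\Delta,\qquad Z=\int_M\sigma^{-2},\qquad d\mu=Z^{-1}\sigma^{-2}dv_g .
\end{gather*}
Write $\mu(f)=\int f\,d\mu$ and $\oint f=Z^{-1}\int_\Sigma f$. The size of the deviation from the ball is measured by
\[
D=\oint\delta,\qquad G=\mu(\eps)+\min(D,m).
\]
By Lemma \ref{crude}, $D\lesssim m^8$. We write $\vartheta=\exp(-cm^{5/2})$, where $c$ may decrease from line to line.

Gradients and norms now refer to $\tilde g$, and $\dv$ refers to $\mu$. We regard $A,\hat A$ as endomorphisms. Let $\Gamma(f)=|\nabla f|^2$, let $\Gamma_2(f)=\frac12L\Gamma(f)-\nabla f\cdot\nabla Lf$, and let $B$ be the $\tilde g$-Hessian of $f$. Direct calculation with Bochner's formula gives
\begin{gather}
|X|^2=1-\eps,\qquad\dv X=m-1+2\eps,\qquad\nabla\eps=-2\hat AX,\label{id1}\\
L\sigma^\kappa=\kappa\big(n+(\kappa-2)(1-\eps)\big)\sigma^\kappa,\qquad Lf=\tr B+(m-1)Xf,\label{id2}\\
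\Gamma_2(f)=|B|^2+Ric_g(\nabla f,\nabla f)+(m-1+2\eps)\Gamma(f)-(m-1)(Xf)^2,\label{G2}\\
LXf-XLf=2\dv(\hat A\nabla f)+4\hat AX\cdot\nabla f .\label{comm}
\end{gather}
If $f_\nu=0$, then on $\Sigma$
\begin{equation}\label{bd}
\partial_\nu\Gamma(f)=-2(\Pi-u_\nu g)(\nabla f,\nabla f)\le-2\delta\,\Gamma(f).
\end{equation}
If instead $f=Lf=0$ on $\Sigma$, then $\partial_\nu\Gamma(f)=2(u_\nu-H)f_\nu^2\le0$. In particular $(M,\tilde g,\mu)$ has nonnegative Bakry--\'Emery curvature and convex boundary.

By \eqref{id1}, $\oint u_\nu=m-1+2\mu(\eps)\le n$, and for $f\ge0$
\begin{equation}\label{hardy}
(m-1)\mu(f)\le\oint u_\nu f+\mu(|Xf|).
\end{equation}
Together with \eqref{xe} this gives, for every $f$,
\begin{equation}\label{poinc}
\oint(f-f_\Sigma)^2\le2\mu(\Gamma(f)),\qquad\mu\big((f-f_\Sigma)^2\big)\lesssim\mu(\Gamma(f))/m .
\end{equation}

\begin{lemma}\label{def}
We have
\[
\mu(|\hat A|^2)\lesssim mG,\quad\mu(|\hat A|^2\sigma^{-m/4})\lesssim m^2,\quad
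\mu(\eps^2)\lesssim\frac Gm,\quad\mu\Big(\log_+\frac1{2|X|^2}\Big)\lesssim\frac{G\log m}m .
\]
\end{lemma}

\begin{proof}
Green's formula for $P$ and $\sigma^{-\kappa}$, with \eqref{P} and \eqref{id2}, gives
\[
2\mu(|A|^2\sigma^{2-\kappa})\le\kappa n\,\mu(\eps\sigma^{2-\kappa})+2m\oint u_\nu\delta .
\]
We have $\oint u_\nu\delta\le\min(D,n)$ and $|\hat A|^2=|A|^2+n\eps^2$, and $\mu(\sigma^{-m/4})\lesssim1$ by \eqref{hardy}. The first two bounds follow with $\kappa=2$ and $\kappa=2+m/4$. For the third, use \eqref{hardy} with $f=\eps^2$, noting that $|X\eps|\le2|\hat A||X|^2$ and that $\eps\le2\delta$ on $\Sigma$. For the last, use truncations of $f=\log_+(1/(2|X|^2))$. Here $|Xf|\le2|\hat A|1_{\eps>1/2}$, and $u_\nu f\lesssim u_\nu\delta\log m+m^{-9}\delta$ on $\Sigma$.
\end{proof}

Let $\Phi_s$ be the flow of $-X$. In the coordinates $x=\Phi_s(p)$, $p\in\Sigma$, $s\ge0$,
\begin{equation}\label{flow}
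dv_g=e^{-ns}u_\nu(p)\,ds\,dA(p).
\end{equation}
These coordinates cover a set of volume $\int_\Sigma u_\nu/n=V$. So the exit point $p(x)$ is defined, and $X\ne0$, almost everywhere. Put $N=X/|X|$.

Let $T_\tau,T_\tau^0$ be the Neumann and Dirichlet semigroups of $L$, with kernels $q_\tau,q^0_\tau$ relative to $\mu$. Fix a finite partition of $\Sigma$ into sets $\Sigma_i$ of positive area, and let $k_i(\tau)=T_\tau1_{\{p\in\Sigma_i\}}$. Then $\sum k_i=1$. For an expression in $\ell=\log k$, let $\E$ denote its average over $i$ with the weights $k_i$. Define
\[
I_\tau=\E\,\Gamma(\ell),\qquad J_\tau=\E(N\ell)^2 .
\]

By \eqref{G2} and the boundary inequalities, $|\nabla Sf|\le T_\tau|\nabla f|$ for $S=T_\tau$, and for $S=T_\tau^0$ when $f|_\Sigma=0$. Differentiating $T_s(S_{\tau-s}f)^\kappa$ in $s$ gives, as in \cite{BGL},
\[
\Gamma(Sf)\le\frac{(T_\tau|f|^\kappa)^{2/\kappa}}{\kappa(\kappa-1)\tau}
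\]
for $f\ge0$ and $1<\kappa\le2$, and for all $f$ if $\kappa=2$. By duality, for every unit vector $e$ at $z$,
\begin{equation}\label{score}
\E(e\ell)^2\le\frac1{2\tau},\qquad\E(e\ell)^4\lesssim\tau^{-2},\qquad
\int\Big|\frac{e\,q^0_\tau(\cdot,x)}{q_\tau(z,x)}\Big|^4q_\tau(z,x)\,d\mu(x)\lesssim\tau^{-2}.
\end{equation}
For the ball $J$ vanishes. The next estimate is where the large dimension matters most.

\begin{proposition}\label{vert}
$\displaystyle\int_0^\infty\mu(J_\tau)\,d\tau\lesssim m^{-1/3}G+\vartheta$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $j(\tau)=\mu(\E(X\ell)^2)$. We claim that for $\tau\le m^7$
\begin{equation}\label{j}
j(\tau)\lesssim m^{3/2}G\,\frac{\log(2+m^2\tau)}{1+m^2\tau}+\vartheta .
\end{equation}
The function $Xk_i$ vanishes on $\Sigma$. It vanishes weakly at $\tau=0$, since the initial data are constant on flow lines. We apply Duhamel's formula to \eqref{comm} and write the result in terms of the stationary reflected diffusion $x_s$ generated by $L$. Let $i$ be the label of $p(x_0)$. Put $h=(\tau-s)/2$, and let $E_s$ be the event that the path avoids $\Sigma$ during $[s+h,\tau]$. Then $X\ell_i(x,\tau)$ is the expectation of $\int_0^\tau\xi_s\,ds$ given $i$ and $x_\tau=x$, where
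\[
\xi_s=1_{E_s}\frac{2\hat A\nabla\ell_i\cdot\nabla_zq_h^0(z,z')-4(\hat AX\cdot\nabla\ell_i)\,q_h^0(z,z')}{q_h(z,z')},\qquad z=x_s,\ z'=x_{s+h},
\]
and $\ell_i$ is evaluated at $(z,s)$. Hence $j(\tau)\le\mathbb E(\int\xi_s\,ds)^2$. Given $x_s$, the label and the future are independent. Diagonalizing $\hat A$ and using \eqref{score}, we get
\begin{equation}\label{xi}
\mathbb E[\xi_s^4\,|\,x_s]\lesssim|\hat A(x_s)|^4s^{-2}\big(1+(\tau-s)^{-2}\big).
\end{equation}

Let $\gamma=(m-1)/2$ and $\Psi=\sigma^{-\gamma}\ge1$. By \eqref{id2}, $L\Psi\le-\gamma^2\Psi$, so $T^0_s\Psi\le e^{-\gamma^2s}\Psi$. The function $\Psi'=\Psi+\Psi^{-1}$ satisfies the Neumann condition and $L\Psi'\le-\gamma^2\Psi'+Cm^2$. So $T_s\Psi\lesssim\Psi$, and
\begin{equation}\label{surv}
\mathbb P(E_s\,|\,x_s)\lesssim e^{-\gamma^2h}\Psi(x_s).
\end{equation}
By \eqref{xi}, \eqref{surv} and the second bound of Lemma \ref{def}, the times with $\tau-s>\sqrt m$ contribute at most $\vartheta$.

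For the remaining times $s<s'$, put $\Theta=(\Psi(x_{s'})/\Psi(x_s))^{1/4}$. Then
\[
\mathbb E[\Theta^21_{E_s}\,|\,x_s]\lesssim e^{-cm^2(s'-s)},\qquad\mathbb E[\Theta^{-2}\,|\,x_{s'}]\lesssim1 .
\]
The second bound follows from reversibility and $T_s\Psi\lesssim\Psi$. For the first, paths that avoid $\Sigma$ during $[s,s']$ are handled by the bound for $T^0\Psi$. Any other path in $E_s$ hits $\Sigma$ by time $\min(s',s+h)$. Restarting it there, where $\Psi=1$, the Cauchy--Schwarz inequality gives $Ce^{-\gamma^2h/2}$, and $2h\ge s'-s$. With $b(s)=(s(\tau-s))^{-1/2}$, \eqref{xi} now yields
\[
\mathbb E|\xi_s\xi_{s'}|\le(\mathbb E\,\xi_s^2\Theta)^{1/2}(\mathbb E\,\xi_{s'}^2\Theta^{-1})^{1/2}
\lesssim\sqrt m\,\mu(|\hat A|^2)\,b(s)b(s')e^{-cm^2(s'-s)} .
\]
Integrating in $s,s'$ proves \eqref{j}.

\emph{Step 2.} Recall that $J_\tau=|X|^{-2}\E(X\ell)^2\le1/(2\tau)$. Therefore
\[
\mu(J_\tau)\le2j(\tau)+\frac{\mu\{\eps>1/2\}}{2\tau},\qquad
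\mu(J_\tau)\le\frac{j(\tau)}{\sqrt\tau}+\frac{\mu\{|X|^4\le\tau\}}{2\tau}.
\]
Use the first bound on $[m^{-6},m^7]$ and the second on $(0,m^{-6})$. By \eqref{j} and Lemma \ref{def}, the integral up to $m^7$ is $\lesssim m^{-1/2}(\log m)^2G+\vartheta$.

\emph{Step 3.} The rest of the integral is at most $\int_{m^7}^\infty\mu(I_\tau)\,d\tau$. This equals $\sum\mu(k_i\log(k_i/\mu(k_i)))$ at time $m^7$, which by convexity is at most $\iint q\log q\,d\mu\,d\mu$ at that time.

Let $o\in\Sigma$, and let $\tilde d$ be the $\tilde g$-distance from $o$. The set $\{\tilde d\le1\}$ contains the $g$-ball of radius $1/2$ about $o$, so its measure is at least $m^{-Cm}$ by Lemma \ref{crude} and volume comparison. The spectral gap \eqref{poinc} implies $\mu\{\tilde d>R\}\le m^{Cm}e^{-cR}$ \cite{BGL}. F.-Y. Wang's Harnack inequality $(T_1f(z))^2\le T_1f^2(z')e^{\tilde d(z,z')^2/2}$ \cite{FW} gives $q_2(z,z)\le m^{Cm}e^{(\tilde d(z)+1)^2/2}$. For $\tau\ge1$, the entropy of $q_\tau(z,\cdot)$ is at most $\log q_2(z,z)$, and also at most $e^{-cm(\tau-1)}q_2(z,z)$. Use the first bound where $\tilde d>m^3$ and the second elsewhere. The total is at most $e^{-cm^3}$.
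\end{proof}

By \eqref{G2} and \eqref{bd}, $(\partial_\tau-L)I\le-2(m-1)(I-J)$ and $\partial_\nu I\le0$. Apply Duhamel's formula from time $\tau/2$, when $I\le n/\tau$. Since $\eps\le1$, we obtain
\begin{equation}\label{epsI}
\mu(\eps I_\tau)\le\mu(\eps)\frac n\tau e^{-(m-1)\tau}+j_1(\tau),\qquad\int_0^\infty j_1\le\int_0^\infty\mu(J_\tau)\,d\tau .
\end{equation}

\section{From Fisher information to area}

In this section $r$ is the radial variable on the cone $(0,\infty)\times M$, with metric $dr^2+r^2\tilde g$. Let
\[
\varrho(r)=\frac{\Sm}{(2\pi)^{n/2}}r^me^{-r^2/2},\qquad
\mathcal L_r=\partial_r^2+\Big(\frac mr-r\Big)\partial_r,\qquad\mathcal L=\mathcal L_r+r^{-2}L .
\]
Unmarked integrals are taken against $\varrho\,dr\,d\mu$. Let $z_t=(R_t,x_t)$ be the stationary reflected diffusion generated by $\mathcal L$. Let $\mathcal M(t)$ be the mutual information between $z_t$ and the label $(R_0,p(x_0))$. For the ball it equals
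\[
\mathcal M_0(t)=-\frac n2\log(1-e^{-2t})=\int_t^\infty n\lambda,\qquad\lambda(t)=\frac1{e^{2t}-1}.
\]
We estimate $\mathcal M-\mathcal M_0$ from both sides.

\begin{proposition}\label{lower}
$\displaystyle\liminf_{t\to0}(\mathcal M-\mathcal M_0)\ge\log\frac{(m-1)Z}{\Sm}-\Big(\frac n{m-1}-\frac12\Big)\mu(\eps)$.
\end{proposition}

\begin{proof}
In the coordinates \eqref{flow}, put $\Lambda=\int_0^s\eps$, so that $\sigma=e^{\Lambda-s}$. Along a flow line the density of $\mu$ is $Z^{-1}u_\nu e^{-(m-1)s-2\Lambda}$. Hence $\mu(\Lambda)\le\mu(\eps)/(m-1)$, and the law of $p(x)$ has density $\varpi\le u_\nu/((m-1)Z)$ on $\Sigma$. By the coarea formula the normal Jacobian of the label map $\Upsilon=(r,p)$ is
\[
\mathrm{Jac}=r^{-m}e^{n\Lambda}|X|/u_\nu(p).
\]

Let $\mathsf P$ be the law of the label. For any kernel $\mathsf Q$, nonnegativity of relative entropy gives $\mathcal M\ge\mathbb E\log\frac{d\mathsf Q(\cdot|z_t)}{d\mathsf P}(\Upsilon(z_0))$. For a small $\kappa>0$ depending on $M$, let
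\[
U_t=\{s\le\kappa\log(1/t),\ t^\kappa\le r\le t^{-\kappa},\ d(x,\Sigma)\ge t^{0.4}\}.
\]
Near $U_t$, two derivatives of $\Upsilon$ and the inverse of $d\Upsilon\,d\Upsilon^*$ are $O(t^{-C_M\kappa})$. For $z\in U_t$ let $\mathsf Q(\cdot|z)$ be $t\mathsf P$ plus $(1-t)$ times the Gaussian, in normal coordinates at $\Upsilon(z)$, with covariance $2t\,d\Upsilon\,d\Upsilon^*$. Elsewhere let $\mathsf Q=\mathsf P$.

The event that $z_t\notin U_t$ or $d(z_0,z_t)>t^{0.49}$ has probability at most a positive power of $t$, and on it the logarithm is at least $\log t$. Off this event we may linearize $\Upsilon$, and the displacement is asymptotically Gaussian with covariance $2tI$. Thus
\[
\mathcal M(t)\ge-\mathbb E\log(\varrho\,\varpi\,\mathrm{Jac})-\frac n2\log(4\pi et)-o(1).
\]
Now $-\mathbb E\log(\varrho\,r^{-m})=\frac n2\log(2\pi e)-\log\Sm$ and $\log|X|\le-\eps/2$. The claim follows.
\end{proof}

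\begin{proposition}\label{upper}
$\displaystyle\limsup_{t\to0}(\mathcal M-\mathcal M_0)\le-\mu(\eps)-c\min(D,m)+C(m^{-1/4}G+\vartheta)$.
\end{proposition}

\begin{proof}
\emph{Step 1: approximation.} Let $\{\zeta_a(r)\}$ be a finite partition of unity by smooth positive functions, constant near $0$ and $\infty$, and let $\tau'>0$. Solve $\partial_tk=\mathcal Lk$, with the Neumann condition, from the data $\zeta_a(r)k_i(\tau')$. With $\tau_t=\int_0^tR^{-2}$, the solutions are
\[
k_{ai}(r,x,t)=\mathbb E_r[\zeta_a(R_t)\,k_i(x,\tau'+\tau_t)].
\]
They sum to $1$ and are bounded above and below. Their derivatives in $x$ are bounded. By interior parabolic estimates, each derivative in $r$ costs at most a factor $r+1/r$. This justifies the integrations by parts below.

Let $\ell=\log k$, let $\E$ be the average with weights $k_{ai}$, and put
\[
F=\E[d\ell\otimes d\ell],\qquad\mathcal I=\E\,\Gamma(\ell),\qquad\mathcal J=\E(N\ell)^2,\qquad v=X\ell .
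\]
Components of $F$ are taken in orthonormal frames of the cone. The mutual information for this family at time $t_0$ is $\int_{t_0}^\infty\!\int\tr F\,dt$. As the partitions are refined and $\tau'\to0$, these quantities approximate $\mathcal M(t_0)$. So it suffices to bound them uniformly.

By convexity of $(a,b)\mapsto a^2/b$,
\[
\mathcal I\le\mathbb E_rI_{\tau'+\tau_t},\qquad\mathcal J\le\mathbb E_rJ_{\tau'+\tau_t}.
\]
Since $1/\tau_t\le t^{-2}\int_0^tR^2$, \eqref{score} likewise gives
\begin{equation}\label{op}
\E(e\ell)^2\le(r^2+n)/(2t)\qquad\text{for $\tilde g$-unit vectors }e .
\end{equation}
For any function $f\ge0$ of $\tau$, reversibility gives
\[
\int_0^\infty\!\!\int(r^{-2}+mr^{-4})\,\mathbb E_rf(\tau_t)\,dt=\mathbb E\int_0^\infty(1+mR_t^{-2})f(\tau_t)\,d\tau_t\lesssim\int_0^\infty f .
\]
For the last inequality, note that $R$ in the clock $\tau$ has invariant density $(m-1)\varrho/r^2$. Both its initial density $r^2/(m-1)$ and $m/r^2$ are $O(1)$ in $L^2$ of that measure. Hence, by Proposition \ref{vert},
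\begin{equation}\label{err1}
\int_0^\infty\!\!\int(r^{-2}+mr^{-4})\mathcal J\,dt\lesssim m^{-1/3}G+\vartheta .
\end{equation}
Put $t_*=m^{3/4}$. The first term of \eqref{epsI} is $\lesssim\mu(\eps)m^2(m\tau)^{-3}$, and $\mathbb E(m\tau_t)^{-6}\lesssim t^{-6}$. So
\begin{equation}\label{err2}
\int_{t_*}^\infty\!\!\int(r^{-2}+r^{-4})\eps\mathcal I\,dt\lesssim mt_*^{-2}\mu(\eps)+m^{-1/3}G+\vartheta\lesssim m^{-1/3}G+\vartheta .
\end{equation}

\emph{Step 2: the Bochner formula.} We have $(\partial_t-\mathcal L)\tr F=-2\E\,\mathbf\Gamma_2(\ell)$, where $\mathbf\Gamma_2$ belongs to $\mathcal L$. On $\Sigma$, by \eqref{bd}, $\partial_\nu\tr F=-2r^{-2}\mathcal B$ and $\partial_\nu\mathcal I=-2\mathcal B$, with $\mathcal B\ge\delta\mathcal I$. Let $\mathbf H$ be the Hessian of $\ell$ on the cone. Its blocks are $\ell_{rr}$, $r^{-1}\nabla(\ell_r-\ell/r)$ and $r^{-2}(B+r\ell_rI)$. From \eqref{id2} and \eqref{G2},
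\[
\mathbf\Gamma_2(\ell)=|\mathbf H|^2+\ell_r^2+\frac{\Gamma(\ell)}{r^2}
+\frac{Ric_g(\nabla\ell,\nabla\ell)+2\eps\Gamma(\ell)-(m-1)v^2}{r^4}-\frac{\ell_r^2}{r^2}+\frac{2(m-1)\ell_rv}{r^3}.
\]
Differentiating $\sum k_{ai}=1$ gives the key identities $\E\,d\ell=0$ and $\E\,\mathbf H=-F$. Let $S=X\otimes X+\frac\eps2I$, acting on $TM$, and let $\mathbf R=\mathbf H+F-(\ell_r/r)S$. Then
\[
\E|\mathbf H|^2=|F|^2+\E|\mathbf R|^2+(2\tr S-|S|^2)\frac{F_{rr}}{r^2}+\frac2{r^3}\E[\ell_r\,S\cdot B],
\]
and $2\tr S-|S|^2=1+m\eps-n\eps^2/4$. By \eqref{id1} and \eqref{id2},
\[
S\cdot B+(m-1)v=\dv(S\nabla\ell)-\tfrac12(m+3)\eps v .
\]
Put $Q=\E[S\nabla\ell\cdot\nabla\ell]=\E v^2+\eps\mathcal I/2$. The product rule gives
\[
\E[\ell_r\dv(S\nabla\ell)]=\dv\E[\ell_rS\nabla\ell]-\partial_rQ+Q/r+r\,\E[\mathbf R_{r\cdot}\cdot S\nabla\ell].
\]
The divergence integrates to zero, because $S\nabla\ell$ is tangent to $\Sigma$. Also
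\[
\int2r^{-3}(Q/r-\partial_rQ)=\int2Q\big((m-2)r^{-4}-r^{-2}\big).
\]
For the remaining cross terms use
\begin{align*}
2r^{-2}|\mathbf R_{r\cdot}\cdot S\nabla\ell|&\le\tfrac12|\mathbf R|^2+r^{-4}\big(2v^2+\tfrac12\eps^2\Gamma(\ell)\big),\\
(m+3)r^{-3}\eps|\ell_rv|&\le\tfrac m4r^{-2}\eps^2\ell_r^2+Cmr^{-4}v^2 .
\end{align*}
Finally let $F^\perp$ be the restriction of $F$ to the orthogonal complement of $N$. This space has dimension $n$. With $b=|F^\perp-\lambda I|$,
\[
|F|^2\ge b^2+2\lambda(\tr F-r^{-2}\mathcal J)-n\lambda^2 .
\]
Collecting terms, we obtain
\begin{equation}\label{boch}
\int\E\,\mathbf\Gamma_2\ge\int(1+2\lambda)\tr F-n\lambda^2+\frac{\mathcal D+b^2}2+\eps\mathcal K-C(1+\lambda)\Big(\frac1{r^2}+\frac m{r^4}\Big)\mathcal J,
\end{equation}
where
\begin{align*}
\mathcal D&=b^2+\E|\mathbf R|^2+r^{-4}\E\,Ric_g(\nabla\ell,\nabla\ell),\\
\mathcal K&=\Big(\frac m{r^2}-1-\frac\eps{2r^2}\Big)\frac{\mathcal I}{r^2}+m(1-\eps)\frac{F_{rr}}{r^2}.
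\end{align*}

For $t>t_*$ we use $\mathcal K\ge-(r^{-2}+r^{-4})\mathcal I$. For $t\le t_*$ we use
\[
|r^{-2}(\mathcal I-\mathcal J)-m\lambda|\le\sqrt m\,b,\qquad|F_{rr}-\lambda|\le b,
\]
together with $\int r^{-2}=1/(m-1)$ and $\int m(m/r^2-1)^2\lesssim1$. These give
\begin{equation}\label{gain1}
\int\frac{b^2}2+\eps\mathcal K\ge2\lambda\mu(\eps)-C(1+\lambda)\mu(\eps^2)-C\int(r^{-2}+r^{-4})\mathcal J .
\end{equation}

\emph{Step 3: the contribution of the boundary.} Let $\Omega=\{1\le t\le2,\ |r-\sqrt m|\le1\}$. We claim that
\begin{equation}\label{gain2}
\iint_\Omega\Big(\mu(\mathcal D)+m^{-2}\oint\mathcal B\Big)dr\,dt\gtrsim\min(D,m).
\end{equation}
On $\Omega$, \eqref{op} and the definitions of $b$ and $\mathbf R$ give
\[
cm^2-Cm\mathcal D\le\mathcal I\lesssim m^2,\qquad r^2\E\,\Gamma(\ell_r)+\E\,\Gamma_2(\ell)\lesssim m^2(\mathcal D+m).
\]
Moreover
\[
L\mathcal I=r^2(\partial_t-\mathcal L_r)\mathcal I+2r^2\E\,\Gamma(\ell_r)+2\E\,\Gamma_2(\ell).
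\]

For a large absolute constant $K$, solve $L\theta=Km\theta$ with $\theta_\nu=\delta$. Then $\theta\ge0$ and $\mu(\theta)=D/(Km)$. By \eqref{poinc}, the energy $e_\theta=Km\mu(\theta^2)+\mu(\Gamma(\theta))=\oint\delta\theta$ satisfies
\[
e_\theta\lesssim\sqrt{De_\theta}+D\sqrt{e_\theta/m}+D^2/m,\qquad\text{so}\qquad e_\theta\lesssim D(1+D/m).
\]
Let $f=1-e^{-\alpha\theta}$ with $0<\alpha\le1$. Green's formula gives
\[
\mu(\mathcal I\,Lf)\le\mu(f\,L\mathcal I)+3\oint\mathcal B .
\]
Since $Lf=(Km\alpha\theta-\alpha^2\Gamma(\theta))e^{-\alpha\theta}$ and $x-x^2\le xe^{-x}\le1$, the left side is at least
\[
cm^2\alpha D-Cm^2\alpha^2e_\theta-CKm^2\mu(\mathcal D).
\]
Average against a smooth bump function on $\Omega$ with bounded derivatives, and move $\partial_t-\mathcal L_r$ onto it. The average of $\mu(f\,L\mathcal I)$ is then $\lesssim m^3\mu(f)+m^2\iint_\Omega\mu(\mathcal D)$, and $m^3\mu(f)\le m^2\alpha D/K$. Take $K$ large and $\alpha=c'/(1+D/m)$ with $c'$ small. This proves \eqref{gain2}.

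\emph{Step 4: integration in time.} Let $e(t)=\int\tr F-n\lambda$. Since $\lambda'=-2\lambda-2\lambda^2$, \eqref{boch} gives $e'+(2+4\lambda)e\le-2\mathcal E$, where
\[
\mathcal E=\int\Big[\frac{\mathcal D+b^2}2+\eps\mathcal K-C(1+\lambda)\Big(\frac1{r^2}+\frac m{r^4}\Big)\mathcal J\Big]+\int_0^\infty\frac\varrho{r^4}\oint\mathcal B\,dr .
\]
For $t_0<1$ put $W(t)=2\lambda(\max(t,t_0))\sinh^2t$. Then
\[
-W'+(2+4\lambda)W=1_{t>t_0},\qquad(1+\lambda)W\le1,
\]
and $W\lambda=e^{-2t}/2$ for $t\ge t_0$. As $W$ vanishes to second order at $0$, we get $\int_{t_0}^\infty e\le-2\int_0^\infty W\mathcal E$. Insert \eqref{err1}, \eqref{err2}, \eqref{gain1} and \eqref{gain2}, noting that $W$ and $\varrho$ are bounded below on $\Omega$. The result is
\[
\int_{t_0}^\infty e\le-(e^{-2t_0}-e^{-2t_*})\mu(\eps)-c\min(D,m)+C\big(t_*\mu(\eps^2)+m^{-1/3}G+\vartheta\big).
\]
By Lemma \ref{def}, $t_*\mu(\eps^2)\lesssim m^{-1/4}G$. The proposition follows.
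\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $|\Sigma|\ge\Sm$ and $M$ is not the unit ball. We have $|\Sigma|=Z(m-1+2\mu(\eps)+D)$ and $D\lesssim m^8$, so
\[
0\le\log\frac{|\Sigma|}{\Sm}\le\log\frac{(m-1)Z}{\Sm}+\frac{CG\log m}m .
\]
Propositions \ref{lower} and \ref{upper} give
\[
0\le-\tfrac12\mu(\eps)-c\min(D,m)+C(m^{-1/4}G+\vartheta).
\]
For large $m$ this forces $G\lesssim\vartheta$. Then
\[
1-\frac{nV}{|\Sigma|}=\frac{ZD}{|\Sigma|}\le D\lesssim\exp(-cm^{5/2}),
\]
which is smaller than $n^{-C_0n^2}$ when $n$ is large. By Theorem \ref{local}, $M$ is the unit ball, a contradiction. The statements about volume follow from $nV\le|\Sigma|$.
\end{proof}

\end{document}
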